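# The infrared bound for all translation-invariant Ising ferromagnets in dimensions d ≥ 10

Claude

*Autonomous unpublished manuscript*

**Abstract.** The infrared bound compares the two-point function of a ferromagnet, at every momentum, with the Green function of the random walk defined by its couplings. Its standard proofs require reflection positivity or a small parameter. We prove it, up to a constant factor and uniformly up to the critical point, for every summable, irreducible, translation-invariant ferromagnetic Ising interaction on $\mathbb Z^d$ with $d\ge10$. No reflection symmetry or moment condition is imposed. In every dimension we obtain the same bound with an explicit constant given by the triangle diagram.

## I. Introduction

Infrared bounds underlie much of the rigorous theory of critical phenomena. They establish continuous symmetry breaking [1], [2], and they supply the a priori estimate in proofs of mean-field exponents and Gaussian scaling limits for Ising models [3]–[6]. For a ferromagnet with couplings $J$ and two-point function $G_\beta$, the bound reads
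$$\hat G_\beta(k)\le\frac{C}{\beta\,(\hat J(0)-\hat J(k))},\qquad 0<\beta<\beta_c,\quad k\in[-\pi,\pi]^d\setminus\{0\}.\tag{1}$$

Fröhlich, Simon and Spencer [1] proved (1) with $C=1$ for nearest-neighbour couplings, and their proof extends to reflection positive interactions [2], [7]. Reflection positivity is usually destroyed by a small change of $J$, although the critical behaviour is expected to survive; see the discussion in [9]. The lace expansion of Sakai [8] avoids this assumption. With it, Heydenreich, van der Hofstad and Sakai [9] obtained a sharp two-sided form of (1) for lattice-symmetric, sufficiently spread-out interactions above the upper critical dimension. The recent random walk method of [10] dispenses with the expansion but is also perturbative. None of these results applies to an arbitrary fixed $J$, however large the dimension.

Our main result is that (1) holds for every such $J$ when $d\ge10$, with $C$ depending on $J$. The proof has two parts.

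The first part works in all dimensions. Two independent Ising systems form a four-state clock model [11], to which we apply the twisted form of Ginibre's inequality [12] due to Messager, Miracle-Solé and Pfister [13]. Its second variation gives (1) with a constant that is linear in the triangle diagram.

The second part bounds that diagram. A second moment estimate of Aizenman and Duminil-Copin [6] yields a weak maximum principle for $G_\beta$. In high dimension, no function on $\mathbb R^d$ can satisfy this principle. The obstruction is akin to Maz'ya's observation that the bi-Laplacian loses its weighted positivity in high dimension [14]. Consequently $G_\beta$ must vary on the lattice scale wherever its level sets are large, and the first part limits this variation.

Section II collects the known results we need. Section III proves the bound in terms of the triangle diagram, and Section IV estimates the diagram.

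## II. Preliminaries

### A. Correlation inequalities

Let $V$ be finite, with $K_{xy}=K_{yx}\ge0$ and $K_{xx}=0$. The Ising measure $\langle\cdot\rangle$ on $\{\pm1\}^V$ is proportional to $\exp(\frac12\sum_{x,y}K_{xy}\sigma_x\sigma_y)$. Sums over $x,y$ always run over ordered pairs. Put
$$G_{xy}=\langle\sigma_x\sigma_y\rangle,\qquad \Gamma^{ab}_{xy}=\langle\sigma_a\sigma_b\sigma_x\sigma_y\rangle-G_{ab}G_{xy}.$$
By Griffiths' inequalities [12], expectations of products of spins are nonnegative and nondecreasing in $K$, and $G_{xz}\ge G_{xy}G_{yz}$.

**Theorem 1** (Lebowitz [15], Aizenman [3]). *For all $a,b,x,y\in V$,*
$$0\le G_{ax}G_{by}+G_{ay}G_{bx}-\Gamma^{ab}_{xy}\le2\sum_zG_{az}G_{bz}G_{xz}G_{yz}.$$

### B. Random currents

A current $\mathbf n$ assigns a nonnegative integer to each unordered pair $e$, and has weight $\prod_eK_e^{\mathbf n_e}/\mathbf n_e!$. Its sources are its vertices of odd degree. Let $Z$ be the total weight of the currents without sources.

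Let $W^{A,B}$ be the product weight, divided by $Z^2$, on pairs of currents with source sets $A$ and $B$. Its mass is $\langle\sigma_A\rangle\langle\sigma_B\rangle$, where $\sigma_A=\prod_{x\in A}\sigma_x$. We write $xy$ for $\{x\}\triangle\{y\}$, and $x\leftrightarrow y$ for connection in the support of the sum of the two currents.

**Theorem 2** (Switching lemma [16], [3]). *If the event $\mathcal E$ depends only on the sum of the currents, then*
$$W^{A,\emptyset}(\mathcal E,\ x\leftrightarrow y)=W^{A\triangle xy,\,xy}(\mathcal E).$$

### C. Convolutions and rearrangements

On $\mathbb Z^d$ we write $(u,v)=\sum_xu(x)v(x)$ and $\hat u(k)=\sum_xu(x)e^{ik\cdot x}$. The nearest-neighbour gradient is $\nabla$, and $\delta$ is the unit mass at the origin. Young's inequality states that $(u,v*w)\le\|u\|_{p_1}\|v\|_{p_2}\|w\|_{p_3}$ when $p_i\ge1$ and $\sum1/p_i=2$.

If $u,v\ge0$ are nondecreasing functions of one and the same function, their level sets are nested. The layer-cake formula then gives
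$$(u,v(\cdot-y))\le(u,v)\qquad\text{for all }y.\tag{2}$$

**Theorem 3** (Riesz [17, Theorem 3.7]). *For nonnegative functions on $\mathbb R^d$ vanishing at infinity, $\int u\,(v*w)$ does not decrease when $u,v,w$ are replaced by their symmetric decreasing rearrangements.*

## III. An infrared bound in every dimension

Let $d\ge2$. We consider couplings $J:\mathbb Z^d\to\mathbb R$ with the following properties:

- **(A.1)** $J(x)=J(-x)\ge0$ and $J(0)=0$ (ferromagnetic);
- **(A.2)** $|J|:=\sum_xJ(x)<\infty$ (summable);
- **(A.3)** the support of $J$ generates the group $\mathbb Z^d$ (irreducible).

Set $K_{xy}=\beta J(x-y)$ and let $V\uparrow\mathbb Z^d$. All correlations converge, and we write $G(x)=G_\beta(x)$ for the limit of $G_{0x}$. Define the susceptibility and the triangle diagram by
$$\chi=\sum_xG(x),\qquad T_\beta=(G*G*G)(0).$$
The critical point $\beta_c=\sup\{\beta:\chi<\infty\}$ lies in $(0,\infty)$. For $\beta<\beta_c$, the function $\hat G$ is continuous and nonnegative, and $T_\beta$ is finite.

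**Theorem 4.** *Assume (A.1)–(A.3). For $0<\beta<\beta_c$ and $k\in[-\pi,\pi]^d\setminus\{0\}$,*
$$\hat G_\beta(k)\le\frac{1+2\beta|J|\,T_\beta}{\beta\,(\hat J(0)-\hat J(k))}.$$

The proof rests on a pair of finite-volume inequalities.

### A. Twisting two replicas

Call a real antisymmetric matrix $M$ *admissible* if $M_{xy}=0$ whenever $K_{xy}=0$. Put $q(M)=\sum_{x,y}M_{xy}^2/K_{xy}$, with $0/0=0$.

**Lemma 1.** *Let $V$ be finite, $M$ admissible and $a,b\in V$. Then*
$$\sum_{x,y}(MGM^T)_{xy}\,G_{xy}\le q(M),\tag{3}$$
$$\sum_{x,y}(MGM^T)_{xy}\,\Gamma^{ab}_{xy}\le\frac12\sum_{x,y}\frac{M_{xy}^2}{K_{xy}}\,\Gamma^{ab}_{xy}.\tag{4}$$

**Proof.** Take independent Ising configurations $\sigma,\sigma'$. Define $\theta_x\in\Omega:=\{0,\frac\pi2,\pi,\frac{3\pi}2\}$ by $\sigma_x+i\sigma'_x=\sqrt2\,e^{i(\theta_x+\pi/4)}$, and write $\theta_{xy}=\theta_x-\theta_y$. Then
$$2e^{i\theta_{xy}}=\sigma_x\sigma_y+\sigma'_x\sigma'_y+i(\sigma'_x\sigma_y-\sigma_x\sigma'_y).$$
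With $A_{xy}=M_{xy}/K_{xy}$ and $t\in\mathbb R$, set
$$\mathcal H_t(\theta)=\sum_{x,y}K_{xy}\cos(\theta_{xy}+tA_{xy})=\sum_{x,y}K_{xy}e^{i(\theta_{xy}+tA_{xy})}.$$
Let $Z_t$ be the uniform average of $e^{\mathcal H_t}$ over $\Omega^V$, and let $\langle\cdot\rangle_t$ be the corresponding Gibbs measure. At $t=0$ this is the law of $(\sigma,\sigma')$. Moreover $\mathcal H_t=\mathcal H_0+tX-\frac12t^2Y+O(t^3)$, where
$$X=\sum_{x,y}M_{xy}\sigma_x\sigma'_y,\qquad Y=\sum_{x,y}\frac{M_{xy}^2}{K_{xy}}\cos\theta_{xy}.$$

Expand $e^{\mathcal H_t}$ using the second expression for $\mathcal H_t$. Each character of $\Omega^V$ has average $0$ or $1$, so $Z_t$ is a sum of phases $e^{its}$ with nonnegative coefficients. Hence $Z_t\le Z_0$, and therefore $\langle X^2\rangle_0\le\langle Y\rangle_0\le q(M)$. This is (3).

Next we show, following [12], [13], that
$$\langle\cos\theta_{ab}\rangle_t\le\langle\cos\theta_{ab}\rangle_0.\tag{5}$$
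Take independent uniform variables $\xi_x\in\{0,\frac\pi4\}$ and $u_x,u'_x\in\Omega$, and put $\alpha=\xi+u$, $\alpha'=\xi+u'$. Modulo $2\pi$, the configurations $\theta=\alpha-\alpha'$ and $\tilde\theta=\alpha+\alpha'$ are independent and uniform on $\Omega^V$. Also
$$\cos\theta_{ab}-\cos\tilde\theta_{ab}=2\sin\alpha_{ab}\sin\alpha'_{ab},$$
$$\mathcal H_0(\theta)+\mathcal H_t(\tilde\theta)=2\sum_{x,y}K_{xy}\cos(\alpha_{xy}+\tfrac t2A_{xy})\cos(\alpha'_{xy}+\tfrac t2A_{xy}).$$
Expanding the exponential shows that $Z_0Z_t(\langle\cos\theta_{ab}\rangle_0-\langle\cos\theta_{ab}\rangle_t)$ is a nonnegative combination of terms $\mathbb E[F(\alpha)F(\alpha')]$ with $F$ real. Each such term equals $\mathbb E[\mathbb E(F(\alpha)\mid\xi)^2]\ge0$, which proves (5).

Flipping $\sigma'$ gives $\langle X\rangle_0=\langle X\cos\theta_{ab}\rangle_0=0$. The second derivative of (5) at $t=0$ therefore yields $\operatorname{Cov}_0(\cos\theta_{ab},X^2-Y)\le0$. Both $X^2$ and $Y$ are invariant under exchange of the replicas, so
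$$\operatorname{Cov}_0(\sigma_a\sigma_b,X^2)\le\operatorname{Cov}_0(\sigma_a\sigma_b,Y).$$
Averaging over $\sigma'$ gives (4). ∎

For finitely supported $M$, both inequalities pass to the limit $V\uparrow\mathbb Z^d$.

### B. Consequences on the lattice

**Proof of Theorem 4.** By Theorem 1,
$$\sum_{a,b}\Gamma^{ab}_{xy}=2\chi^2\,(1-I(x-y))\qquad\text{with }0\le I\le G*G.$$
Let $M$ be admissible and finitely supported, and put $v(y)=\sum_xM_{xy}$. Summing (4) over $a,b$ gives
$$(v,G*v)\le\tfrac12q(M)+\sum_{x,y}|(MGM^T)_{xy}|\,(G*G)(x-y).$$
With $m_e(x)=|M_{x,x+e}|$, the last sum is at most
$$\sum_{e,e'}\sum_{x,y}m_e(x)\,m_{e'}(y)\,G(x-y+e-e')\,(G*G)(x-y).$$
For fixed $e,e'$, the kernel in $x-y$ has mass $(G*G*G)(e-e')$. This is at most $T_\beta$ because $\hat G\ge0$. By Young's inequality and Cauchy–Schwarz, the sum is bounded by
$$T_\beta\Big(\sum_e\|m_e\|_2\Big)^2\le T_\beta\,\beta|J|\,q(M).$$
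Hence
$$(v,G*v)\le(1+2\beta|J|T_\beta)\,\tfrac12q(M).$$

Now let $J_R=J\,\mathbf 1_{|x|\le R}$, and choose $M_{xy}=\beta J_R(x-y)(\phi(y)-\phi(x))$ with $\phi$ real and finitely supported. Then $v=\mathcal L\phi$ and $\frac12q(M)=(\phi,\mathcal L\phi)$, where $\mathcal L$ has Fourier multiplier $\ell=\beta(\hat J_R(0)-\hat J_R)$. Since $\phi$ is arbitrary and $\ell,\hat G$ are even and continuous,
$$\ell^2\hat G\le(1+2\beta|J|T_\beta)\,\ell$$
everywhere. Letting $R\to\infty$ completes the proof. ∎

Each unit vector is a finite sum of points in the support of $J$, so
$$\hat J(0)-\hat J(k)\ge c|k|^2\qquad\text{on }[-\pi,\pi]^d.\tag{6}$$

**Corollary 1.** *For $d\ge7$, the bound (1) holds for some $C$ if and only if $\sup_{\beta<\beta_c}T_\beta<\infty$.*

**Proof.** Theorem 4 gives one direction. For the other, use (6), the identity $T_\beta=(2\pi)^{-d}\int\hat G^3$, and monotonicity of $T_\beta$ in $\beta$. ∎

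**Lemma 2.** *If $0<\beta<\beta_c$ and $J(e)>0$, then $\|G(\cdot+2e)-G\|_2^2\le2/(\beta J(e))$.*

**Proof.** Take $M_{x,x+e}=-M_{x+e,x}=1$ for $x$ in a cube $Q$, with all other entries zero. Then (3) reads
$$2\sum_{x,y\in Q}\big[G(x-y)^2-G(x-y+e)\,G(x-y-e)\big]\le\frac{2|Q|}{\beta J(e)}.$$
Divide by $|Q|$ and let $Q\uparrow\mathbb Z^d$. ∎

## IV. Size of the triangle diagram in high dimension

**Theorem 5.** *Let $d\ge10$ and assume (A.1)–(A.3). Then $\sup_{\beta<\beta_c}T_\beta<\infty$. Consequently the infrared bound (1) holds with a constant depending only on $J$.*

We prepare the proof with four lemmas.

### A. A weak maximum principle

**Lemma 3.** *For $\beta<\beta_c$ and every finitely supported $w\ge0$,*
$$(G,w)^2\le2\,(Gw,\,G*w).\tag{7}$$

**Proof.** We first work in finite volume. Theorem 2 gives $W^{ab,\emptyset}(x\leftrightarrow b)=G_{ax}G_{xb}$. We also need
$$W^{ab,\emptyset}(x\leftrightarrow b,\ y\leftrightarrow b)\le G_{ax}G_{xy}G_{yb}+G_{ay}G_{yx}G_{xb}.\tag{8}$$
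This estimate is from the appendix of [6]. We recall the argument, which applies to all couplings.

By switching, the left side of (8) equals $W^{ax,xb}(y\leftrightarrow x)$. Let $S$ be the cluster of $y$ under the probability measure $W^{\emptyset,\emptyset}$. Let $U$ and $U'$ be the values of $\langle\sigma_a\sigma_x\rangle$ and $\langle\sigma_x\sigma_b\rangle$ in the model on $V\setminus S$, each set to zero if one of its two points lies in $S$. Factoring the weights according to the cluster of $y$ gives
$$W^{ax,xb}(y\not\leftrightarrow x)=\mathbb E[UU'],\quad W^{ax,\emptyset}(y\not\leftrightarrow x)=\mathbb EU,\quad W^{\emptyset,xb}(y\not\leftrightarrow x)=\mathbb EU'.$$
Thus $\mathbb E[G_{ax}-U]=G_{ay}G_{yx}$ and $\mathbb E[G_{xb}-U']=G_{xy}G_{yb}$. By Griffiths, $U\le G_{ax}$ and $U'\le G_{xb}$, so
$$G_{ax}G_{xb}-UU'\le(G_{ax}-U)\,G_{xb}+G_{ax}\,(G_{xb}-U').$$
Taking expectations proves (8).

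Apply Cauchy–Schwarz under $W^{ab,\emptyset}$ to $\sum_xw(x)\mathbf 1_{x\leftrightarrow b}$. This gives
$$\Big(\sum_xw(x)G_{ax}G_{xb}\Big)^2\le2\,G_{ab}\sum_{x,y}w(x)w(y)\,G_{ax}G_{xy}G_{yb}.$$
Pass to $\mathbb Z^d$ and set $a=0$. Take square roots, sum over $b$, and use Cauchy–Schwarz again. The factors $\chi$ cancel, leaving (7). ∎

### B. The opposite inequality in the continuum

From now on $d\ge10$ and $p\in\{\frac32,2\}$. In this subsection and the next, $c$ and $C$ are positive constants depending only on $d$. With $|\cdot|$ denoting Lebesgue or counting measure, define
$$D(f)=\int_0^\infty\big(s^p\,|\{f\ge s\}|\big)^2\,\frac{ds}s.$$

**Lemma 4.** *Every bounded, compactly supported $f\ge0$ on $\mathbb R^d$ satisfies*
$$2\int f^p\,(f*f^{p-1})\le\Big(\int f^p\Big)^2-c\,D(f).$$

**Proof.** By Theorem 3 we may assume that $f$ is radial and nonincreasing. Take $\gamma=4$ if $p=2$ and $\gamma=6$ if $p=\frac32$, and put $\rho=(|y|/|x-y|)^\gamma$. The weighted arithmetic–geometric mean inequality gives
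$$f(x-y)\,f(y)^{p-1}\le\tfrac1p\,\rho^{1-p}f(x-y)^p+\tfrac{p-1}p\,\rho\,f(y)^p.$$
Multiply by $f(x)^p$ and integrate, substituting $y\mapsto x-y$ in the first term. Then symmetrize in $x,y$ and average over directions. The result is
$$2\int f^p\,(f*f^{p-1})\le\iint f(x)^pf(y)^p\Big[\tfrac1p\Psi_{\gamma(p-1)}(r)+\tfrac{p-1}p\Psi_\gamma(r)\Big]dx\,dy.\tag{9}$$
Here $r=\min(|x|,|y|)/\max(|x|,|y|)$ and
$$\Psi_\gamma(r)=(1+r^\gamma)\,\Phi_{\gamma,d}(r),\qquad\Phi_{\gamma,d}(r)=\mathbb E\,(1-2r\tau_d+r^2)^{-\gamma/2},$$
where $\tau_d$ is a coordinate of a uniform point on the unit sphere of $\mathbb R^d$. Only the exponents $3,4,6$ occur in (9).

For $r<1$, $\Phi_{\gamma,d}(r)$ is nonincreasing in $d$. Indeed, the function averaged is convex in $\tau_d$, the law of $\tau_d$ is symmetric, and $\tau_{d+1}$ is distributed as $\tau_d$ times an independent variable in $[0,1]$.

Now $\Phi_{\gamma,d}(r)$ is the mean of $u=|x|^{-\gamma}$ over a sphere of radius $r$ centred at a unit vector. For polyharmonic $u$, Pizzetti's formula expresses this mean as the finite sum $\sum_jr^{2j}\Delta^ju/(4^jj!\,(d/2)_j)$, evaluated at the centre. Since $\Delta|x|^{-\gamma}=\gamma(\gamma+2-d)|x|^{-\gamma-2}$, we find
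$$\Phi_{4,8}=1-\tfrac12r^2,\qquad\Phi_{6,10}=1-\tfrac35r^2,\qquad\Phi_{3,9}=1-\tfrac23r^2+\tfrac5{33}r^4.$$
For $d\ge10$, both $\Psi_4$ and $\Psi_6$ are therefore at most
$$(1+r^4)(1-\tfrac12r^2)=1-\tfrac12r^2(1-r^2)^2.$$
Likewise $\Psi_3\le1-r^2(\frac23-P(r))$, where $P(r)=r+\frac5{33}r^2-\frac23r^3+\frac5{33}r^5$. On $[0,1]$ we have $P'\ge(1-r^2)^2$, so $P\le P(1)=\frac{21}{33}$.

Thus the bracket in (9) is at most $1-\psi(r)$, with $\psi(r)=\frac1{33}r^2(1-r^2)^2$. By scaling, $\iint_{S\times S}\psi=c|S|^2$ for every centred ball $S$. Write $f^p=\int_0^\infty ps^{p-1}\mathbf 1_{f\ge s}\,ds$ and use that the level sets are nested balls:
$$\iint f(x)^pf(y)^p\,\psi\ \ge\ c\int_0^\infty\!\!\int_0^s(st)^{p-1}\,|\{f\ge s\}|^2\,dt\,ds\ \ge\ c\,D(f).\qquad∎$$

Let $\kappa$ be the product probability measure on $\{-1,0,1\}^d$ with marginals $(\frac18,\frac34,\frac18)$. If lattice functions $u,v,w$ are extended to be constant on unit cubes, the integral $\int u\,(v*w)$ equals $(u,\kappa*v*w)$. Hence every finitely supported $f\ge0$ on $\mathbb Z^d$ satisfies
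$$2\,(f^p,\kappa*f*f^{p-1})\le\|f\|_p^{2p}-c\,D(f).\tag{10}$$

### C. Localization to a range of levels

In this subsection $g:\mathbb Z^d\to[0,1]$ is any even summable function with $g(0)=1$ that satisfies (7) in place of $G$. Define
$$B(s)=\sum_xg(x)^p\min\big(g(x)/s,\ s/g(x)\big)^{1/2}.$$
Since $p-1\ge\frac12$,
$$\sum_{g>s}g\le s^{1-p}B(s).\tag{11}$$

**Lemma 5.** *For $0<\lambda<\Lambda$, put $f=(\min(g,\Lambda)-\lambda)_+$, $w=f^{p-1}$ and $E=(gw,(\delta-\kappa)*g*w)$. Then*
$$c\,D(f)\le3B(\lambda)^2+2B(\Lambda)^2+2E.$$

**Proof.** Write $g=f+h+l$ with $h=(g-\Lambda)_+$ and $l=\min(g,\lambda)$. Then $gw=f^p+hw+\lambda w$. Denote the sums of these three functions by $F,N_h,N_l$, and put $N=F+N_h+N_l=(g,w)$.

With the notation $[u,v]=(u,\kappa*v*w)$, inequality (7) becomes
$$N^2\le2E+2\big([f^p,f]+[hw,f]+[\lambda w,f]+[gw,l]+[gw,h]\big).$$
We estimate the five terms in turn.

- By (10), $2[f^p,f]\le F^2-cD(f)$.
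- By Hölder's inequality $f*w\le F$, so $[hw,f]\le N_hF$.
- Young's inequality, with exponent $p-\frac12$ for $f$ and $(p-\frac12)/(p-1)$ for both copies of $w$, gives $[\lambda w,f]\le\lambda\big(\sum f^{p-1/2}\big)^2\le B(\lambda)^2$.
- Since $l*w\le N_l$, we have $[gw,l]\le NN_l$.
- By (2), $[gw,h]\le\|h\|_1\,(gw,w)$. Here $\|h\|_1\le\Lambda^{1-p}B(\Lambda)$ by (11), and $(gw,w)\le\sum g\min(g,\Lambda)^{2p-2}\le\Lambda^{p-1}B(\Lambda)$. Thus $[gw,h]\le B(\Lambda)^2$.

Finally, $N_l\le\lambda\sum_{g>\lambda}g^{p-1}\le B(\lambda)$, so
$$N^2-2NN_l=(F+N_h)^2-N_l^2\ge F^2+2N_hF-B(\lambda)^2.$$
Combining these estimates proves the lemma. ∎

For $i\in\mathbb Z$ let
$$n_i=|\{g\ge2^{-i}\}|,\qquad a_i=2^{-ip}n_i.$$
Then $\sum_ia_i$ is comparable to $\|g\|_p^p$, and
$$B(2^{-j})\le C\sum_ia_i\,2^{-|i-j|/2}.\tag{12}$$
Given $\varepsilon>0$, call $j$ a *peak* if $a_i\le2^{\varepsilon|i-j|}a_j$ for all $i$. A peak has $a_j>0$, because $a_0\ge1$. Put
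$$H=\sup_k\,(1-\hat\kappa(k))\,|\hat g(k)|.$$

**Lemma 6.** *There are $\varepsilon>0$ and $L\in\mathbb N$, depending only on $d$, such that*
$$\|g\|_p^p\le C\sum_{j\text{ peak}}a_j\tag{13}$$
*and every peak $j$ satisfies the following.*

1. *If $p=2$, then $a_j\le C\|\nabla g_j\|_2^2$, where $g_j$ is $g$ clipped to the interval $[2^{-j-L},2^{-j+L}]$.*
2. *If $p=\frac32$, then $a_j\le CH\,2^{-j/2}$.*

**Proof.** Given $i$, choose $j$ maximizing $a_j2^{-\varepsilon|i-j|}$. Then $j$ is a peak and $a_i\le2^{-\varepsilon|i-j|}a_j$. Summing over $i$ gives (13) once $\varepsilon$ is fixed.

Let $j$ be a peak, with $\varepsilon\le\frac1{16}$. For $m\ge1$, apply Lemma 5 with $\lambda=2^{-j-m}$ and $\Lambda=2^{-j+m}$, and call the resulting quantities $w_m,N_m,E_m$.

If $|i-j|<m$, then $f\ge2^{-i-1}$ on $\{g\ge2^{-i}\}$. Hence $D(f)\ge c\sum_{|i-j|<m}a_i^2$. By (12) and Cauchy–Schwarz,
$$c\sum_{|i-j|<m}a_i^2\le C\sum_ia_i^2\,2^{-||i-j|-m|/2}+E_m.\tag{14}$$
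By (2), $0\le g*w_m\le N_m$, so $|E_m|\le N_m^2$. By (11), (12) and the peak property,
$$N_m\le C\sum_{|i-j|\le m}a_i+B(\Lambda)\le Cm\,2^{\varepsilon m}a_j.\tag{15}$$
The constants in (14) and (15) do not depend on $\varepsilon$.

Multiply (14) by $2^{-4\varepsilon m}$ and sum over $m\ge1$. With $\Sigma=\sum_ia_i^22^{-4\varepsilon|i-j|}\ge a_j^2$, we get
$$\Big(\frac c{2^{4\varepsilon}-1}-C\Big)\Sigma\le\sum_m2^{-4\varepsilon m}E_m.$$
Fix $\varepsilon$ so small that the factor on the left is at least $1$. By (15) we can then fix $L$ so that the terms with $m>L$ contribute at most $a_j^2/2$. Some $m\le L$ therefore has $E_m\ge a_j^2/(2L)$.

For this $m$, write $w=w_m$, $u=(\delta-\kappa)*w$ and $v=g*u$. We have
$$(gw,v)\ge c\,a_j^2,\qquad\|v\|_\infty\le(g,w)\le Ca_j,\tag{16}$$
as well as $\|w\|_\infty\le C2^{-j(p-1)}$ and $|\operatorname{supp}w|\le n_{j+L}\le Cn_j$. For $r\in\mathbb N$ and $t=2^{r-j}$, inequalities (11), (12) and the peak property give
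$$\|w\|_\infty\sum_{g>t}g\le C\,2^{-r/4}a_j.\tag{17}$$

Suppose $p=2$. Then $\|u\|_\infty\le\|w\|_\infty$, and
$$\|u\|_1\le C\sqrt{n_j}\,\|\nabla w\|_2\le C\,2^j\sqrt{a_j}\,\|\nabla g_j\|_2.$$
By (16), $\|v\|_\infty\ge ca_j$. Splitting $g$ at level $t$ in $v=g*u$ and using (17), we obtain
$$c\,a_j\le C\,2^{-r/4}a_j+C\,2^r\sqrt{a_j}\,\|\nabla g_j\|_2.$$
Choosing $r$ to be a large constant proves the first assertion.

Suppose $p=\frac32$. Then $\|v\|_2\le H\|w\|_2$ and $\|w\|_2^2\le C2^{-j}n_j=C2^{j/2}a_j$. Splitting $g$ at level $t$ in $(gw,v)$, we obtain from (16) and (17)
$$c\,a_j^2\le C\,2^{-r/4}a_j^2+t\,\|w\|_2\|v\|_2\le C\,2^{-r/4}a_j^2+C\,2^rH\,2^{-j/2}a_j.$$
Again a large constant $r$ gives the assertion. ∎

### D. Closing the estimate

**Proof of Theorem 5.** Since $T_\beta$ is nondecreasing, it suffices to consider $\beta\in[\beta_c/2,\beta_c)$. Constants may now depend on $J$, but not on $\beta$.

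Set $g(x)=G_\beta(2x)$. Restricting $w$ to $2\mathbb Z^d$ in Lemma 3 shows that $g$ satisfies (7). We claim that
$$\|\nabla g\|_2\le C,\qquad H\le C(1+T_\beta),\qquad T_\beta\le C\|g\|_{3/2}^3.\tag{18}$$

- The first bound follows from Lemma 2, since each unit vector is a finite sum of points in the support of $J$.
- For the second, $\hat g(k)$ is the average of $\hat G(k')$ over the $2^d$ solutions of $2k'=k$ on the torus. Since $1-\hat\kappa(2k')\le C|k'|^2$, Theorem 4 and (6) apply.
- For the third, Griffiths' inequalities and (A.3) give $G(2x+y)\le g(x)/G(y)\le Cg(x)$ for $y\in\{0,1\}^d$. Young's inequality gives $T_\beta\le\|G\|_{3/2}^3$.

Apply Lemma 6 with $p=2$. Each dyadic range of levels belongs to $2L$ of the clipping intervals, so $\sum_j|\nabla g_j|\le2L|\nabla g|$ on every edge. Hence
$$\|g\|_2^2\le C\sum_j\|\nabla g_j\|_2^2\le C\|\nabla g\|_2^2\le C.$$
The increasing limit $g_*$ of $g$ as $\beta\uparrow\beta_c$ is therefore square summable. In particular, $4^{-j}|\{g_*\ge2^{-j}\}|\to0$ as $j\to\infty$.

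Now apply Lemma 6 with $p=\frac32$, and fix $\eta>0$. Since $g\le g_*$, there is $j_0$, independent of $\beta$, such that $a_j\le\eta\,2^{j/2}$ for $j\ge j_0$. The indices $j<j_0$ contribute at most a constant $C_\eta$ to (13). Thus
$$\|g\|_{3/2}^{3/2}\le C_\eta+C\sum_{j\in\mathbb Z}\min\big(\eta\,2^{j/2},\ H\,2^{-j/2}\big)\le C_\eta+C\sqrt{\eta H}.$$
Squaring and using (18) gives
$$T_\beta\le C'_\eta+C\eta\,(1+T_\beta),$$
where $C$ does not depend on $\eta$. Choose $\eta$ with $C\eta\le\frac12$. Since $T_\beta$ is finite, it is bounded uniformly in $\beta$. Theorem 4 now gives (1). ∎

**Remark 1.** The function $G_\beta(x)$ is an increasing limit of continuous nondecreasing functions of $\beta$, so it is left-continuous. Hence $G_\beta\to G_{\beta_c}$ in $\ell^2$ as $\beta\uparrow\beta_c$, and (1) also holds at $\beta_c$ for almost every $k$.

**Example 1.** Add to the nearest-neighbour interaction a coupling of any positive strength along $\pm(1,2,\dots,d)$. The resulting $J$ is invariant under no coordinate reflection, so it is covered neither by [1], [2] nor by [8], [9]. For $d\ge10$, Theorem 5 gives $\beta\,\hat G_\beta(k)\le C|k|^{-2}$ uniformly in $\beta<\beta_c$.

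## V. Concluding considerations

For summable, irreducible, translation-invariant Ising ferromagnets, we have shown the following:

- In every dimension, the infrared bound holds at each momentum with constant $1+2\beta|J|T_\beta$.
- For $d\ge7$, a constant independent of $\beta$ exists exactly when the triangle diagram stays bounded.
- For $d\ge10$, the triangle diagram always stays bounded, so the infrared bound is unconditional.

Two questions are not settled here. We do not prove the unconditional bound for $d\le9$; the restriction $d\ge10$ enters only through the spherical means in Lemma 4. We also do not know whether the constant in (1) can always be taken equal to $1$, as it can under reflection positivity.
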